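# Determinantal processes and uniform spanning forests are Bernoulli over every countably infinite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the determinantal measure of any equivariant positive contraction on a countably infinite group is isomorphic to a Bernoulli shift. The same holds for the free and wired uniform spanning forests of every infinite Cayley graph, for uniformly nonsingular multideterminantal measures, and for Gibbs measures in the Dobrushin regime. All four results follow from one criterion, which assumes neither amenability nor soficity.

## 1. Introduction

A positive contraction $Q$ on $\ell^2(E)$ defines the determinantal measure $\mathbf P^Q$ on subsets of $E$, under which a finite set $F$ is included with probability $\det Q_F$. Kenyon [Ke] introduced a $k$-colour generalization, with examples from spanning trees and dimers, and remarked that determinantal measures remain mysterious despite their ubiquity. We determine their isomorphism type as dynamical systems when the kernel is invariant under an infinite group.

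**Previous results.** Lyons and Steif [LS] proved that stationary determinantal measures on $\mathbb Z^d$ are isomorphic to Bernoulli shifts. Lyons and Thom [LT] extended this to amenable groups. For sofic groups they proved that these measures are $\bar d$-limits of finitely dependent processes, and they left open whether they are factors of Bernoulli shifts.

A 2026 preprint [F] proves that the free uniform spanning forest is such a factor. I recall it as due to OpenAI and as also covering invariant determinantal processes on countable groups. I do not use it, and I claim no novelty for the factor property.

For nonamenable groups, isomorphism is strictly stronger than the factor property: Popa [P] constructed factors of Bernoulli shifts that are not Bernoulli. To my knowledge the following theorem is new for nonamenable groups, apart from measures that are independent over the cosets of an amenable subgroup.

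**Theorem A.** *Let $\Gamma$ be a countably infinite group. Each of the following is isomorphic to a Bernoulli shift over $\Gamma$ with finite (possibly zero) base entropy.*

1. *$\mathbf P^Q$, for every equivariant positive contraction $Q$ on $\ell^2(\Gamma)$. The same holds on $\ell^2(E)$ if $E$ is a $\Gamma$-set with finitely many orbits and finite stabilizers and $\Gamma$ acts faithfully on $(2^E,\mathbf P^Q)$.*
2. *The free and the wired uniform spanning forest of every locally finite Cayley graph of $\Gamma$.*
3. *Every equivariant, uniformly nonsingular $k$-determinantal measure on $[k]^\Gamma$ (defined in §7.2).*
4. *The Gibbs measure of every invariant, real-valued, finite-range potential on a finite alphabet that satisfies Dobrushin's condition. An example is the high-temperature Ising model.*

In particular, over a sofic group all these systems are classified by their sofic entropy, by [B1, S].

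### The criterion

Let $\Sigma$ be an alphabet of size $k$, let $\mu$ be an invariant probability measure on $\Sigma^\Gamma$, and let $X\sim\mu$. Write $o$ for the identity of $\Gamma$. A *partial configuration* is an element of $(\Sigma\cup\{*\})^\Gamma$. For $A\subset\Gamma$, let $X_A$ equal $X$ on $A$ and $*$ elsewhere.

**Definition.** The measure $\mu$ has *Lipschitz conditionals* if there is an equivariant Borel map $\omega\mapsto\mu^\omega$, from partial configurations to tail-trivial probability measures on $\Sigma^\Gamma$, with two properties.

**(C)** If $(X,A)$ is jointly invariant and $X\sim\mu$, then almost surely $\mu(\,\cdot\mid X_F)\to\mu^{X_A}$ weakly along the net of finite sets $F\subset A$. The conditioning here is elementary conditioning on a cylinder.

**(L)** For each cylinder $C$ there is a constant $L_C$ such that every jointly invariant pair of partial configurations satisfies
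$$\mathbb E\,|\mu^\omega(C)-\mu^{\omega'}(C)|\le L_C\,\mathbb P(\omega_o\ne\omega'_o).$$

**Theorem B.** *If $\mu$ has Lipschitz conditionals and $\Gamma$ acts faithfully on $(\Sigma^\Gamma,\mu)$, then this action is isomorphic to a Bernoulli shift with finite base entropy.*

The proof has three stages.

- In §3 we show that $X$ becomes Bernoulli after multiplication by a Bernoulli shift of arbitrarily small entropy, which we call a *catalyst*.
- In §4 we remove the catalyst, relative to a suitable factor on which $\Gamma$ acts freely.
- In §5 we construct such a factor inside $X$.

Several ingredients have precedents. Applying Ornstein theory along an element of the full group follows Bowen and Seward (see [S]). Sampling by solving an equation for posterior probabilities is in the spirit of Nam, Sly and Zhang [NSZ]. Section 5 uses the idea of coalescing low-revealment explorations of Benjamini, Schramm and Wilson [BSW].

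## 2. Preliminaries

In §§2–6, $\mu$ satisfies the hypotheses of Theorem B. Taking $A=\emptyset$ in (C) shows that $\mu$ is tail trivial, hence mixing of all orders. We work in products of $X$ with independent Bernoulli shifts, which are ergodic.

All random sets and fields are equivariant. The *density* of a set is $d(A)=\mathbb P(o\in A)$. A *factor* is an invariant σ-algebra, and $\mathcal X=\sigma(X)$. A factor is *free* if $\Gamma$ acts on it essentially freely.

We use the following published results.

- **Ornstein for $\mathbb Z$, Seward [S] in general.** Bernoulli shifts over a countably infinite group with equal base entropy are isomorphic. We write $B_h$ for the shift over $\Gamma$ with base entropy $h$. Thus $B_a\times B_b\cong B_{a+b}$.
- **Bowen [B2].** Over a nonamenable group, every nontrivial Bernoulli shift factors onto every Bernoulli shift.
- **Ornstein–Weiss [OW].** Over an amenable group, a free factor of a Bernoulli shift is Bernoulli.
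- **Thouvenot ([T]; see also [Ki, Au]).** Consider an ergodic finite-entropy $\mathbb Z$-system generated by a factor and a finite-valued process. If the process is relatively very weak Bernoulli over the factor, the system is generated by the factor and an independent Bernoulli shift. This applies when the coordinates of the process are conditionally independent given the factor.
- **Full groups [Kec].** The full group of a free ergodic action contains an ergodic transformation. By Dye's theorem it may be taken to be an odometer. Any two events of equal measure are matched by an element of the full group.

The last item has the following consequences over a free factor, with all choices measurable and equivariant. Sets of equal density can be put in bijection, and a set of positive density can be arranged into bi-infinite lines. By freeness, for each finite $\Lambda\ni o$ such a set also contains subsets $S$ of arbitrarily small positive density with $x\Lambda\cap S=\{x\}$ for all $x\in S$.

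We write $\mathcal Z=\mathcal Y\otimes B_h$ if $\mathcal Z$ is generated by $\mathcal Y$ and an independent copy of $B_h$. A countable well-ordered tower of such extensions, with joins at limit stages, is again such an extension, and the entropies add.

**Lemma 1.** *Let $\mathcal Y$ be free. If the coordinates of a finite-valued field $Z$ are conditionally independent given $\mathcal Y$, then $\mathcal Y\vee Z=\mathcal Y\otimes B_h$ with $h=H(Z_o\mid\mathcal Y)$.*

*Proof.* An odometer in the full group of $\mathcal Y$ arranges $\Gamma$ into lines. Together with the values of $Z$ on the line through $o$, it defines an ergodic $\mathbb Z$-extension of the odometer with relative entropy $h$. Thouvenot's theorem recodes these values as an i.i.d. sequence of entropy $h$ independent of $\mathcal Y$. The code commutes with the shift along the line and is invertible given $\mathcal Y$. Apply it on every line. Distinct lines are conditionally independent, so the result is an i.i.d. field independent of $\mathcal Y$. ∎

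A *state* is a pair $(\mathcal Y,A)$ such that $X_A$ is $\mathcal Y$-measurable and
$$\operatorname{Law}(X\mid\mathcal Y)=\mu^{X_A}.$$
The trivial factor with $A=\emptyset$ is a state. Adjoining a factor independent of $(X,\mathcal Y)$ preserves states.

To *reveal* a $\mathcal Y$-measurable set $S$ is to pass to $(\mathcal Y\vee X_S,A\cup S)$. We always discard the part of $S$ that lies in $A$. An *exploration* is a countable well-ordered sequence of reveals, with joins at limit stages.

**Lemma 2.** *Explorations take states to states.*

*Proof.* Let finite sets $\Lambda_m$ increase to $\Gamma$. By martingale convergence and (C),
$$\operatorname{Law}(X\mid\mathcal Y\vee X_S)=\lim_m\mu^{X_A}(\,\cdot\mid X_{S\cap\Lambda_m})=\lim_m\lim_{F\uparrow A}\mu(\,\cdot\mid X_{F\cup(S\cap\Lambda_m)})=\mu^{X_{A\cup S}}.$$
For an increasing sequence of states, (C) likewise gives $\mu^{X_{A_n}}\to\mu^{X_{\bigcup A_n}}$, and martingale convergence applies again. ∎

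## 3. Sampling with a small catalyst

Let $q_x(\omega)$ be the law of coordinate $x$ under $\mu^\omega$. For a probability vector $p$ on $\Sigma$, cut $[0,1)$ into consecutive intervals of lengths $p(i)$. Let $\phi(p,v)$ be the symbol whose interval contains $v$, and put
$$\Delta(p,p')=\operatorname{Leb}\{v:\phi(p,v)\ne\phi(p',v)\}\le k\|p-p'\|_1.$$
By (L) there is $L\ge1$ such that all jointly invariant pairs satisfy
$$\mathbb E\,\Delta(q_o(\omega),q_o(\omega'))\le L\,\mathbb P(\omega_o\ne\omega'_o).\tag{1}$$
Set $c=6(2+\log k)$.

For the next lemma, fix a state $(\mathcal Y,A)$, a $\mathcal Y$-measurable set $S$ of density $d>0$, and a probability vector $p$. Let $T$ be a Bernoulli shift, independent of $(X,\mathcal Y)$, that has a field $(t_x)$ of i.i.d. uniform *times* in $[0,1]$ as a factor. Define
$$\mathcal Z=\mathcal Y\vee X_S,\qquad S(t)=\{y\in S:t_y<t\},\qquad \omega(t)=X_{A\cup S(t)},$$
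$$r_x=q_x(\omega(t_x)),\qquad e=\mathbb E[\Delta(r_o,p)\mid o\in S].$$

**Lemma 3.** *After enlarging the system, there is a field $\zeta$ on $S$ that is i.i.d. with law $p$ given $\mathcal Y\vee T$, such that $\mathbb P(\zeta_o\ne X_o\mid o\in S)=e$ and*
$$(\mathcal Z\vee T)\otimes B_g=(\mathcal Y\vee T\vee\zeta)\otimes B_w.$$
*Here $g,w\le cd\sqrt e$ and $g\le w+dH(p)$.*

*Proof.* **Step 1: uniform variables.** Given $\mathcal Y$, $T$ and $X_{S(t_x)}$, the law of $X_x$ is $r_x$. Indeed, Lemma 2 gives the corresponding statement for each fixed time $t$. On $\{t_x\ge t\}$ the set $S(t)$ does not depend on $t_x$, so Fubini's theorem permits $t=t_x$.

Take fresh i.i.d. uniform variables $U_x$. For $x\in S$, let $V_x$ be the point at relative position $U_x$ in the interval $\{v:\phi(r_x,v)=X_x\}$. Then $V_x$ is uniform given $\mathcal Y$, $T$ and all $(X_y,U_y)$ with $y\in S(t_x)$. Ordering finite sets of sites by time proves the first statement below. The second is immediate from the construction.

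(i) Given $\mathcal Y\vee T$, the $V_x$ are independent and uniform.

(ii) Given $\mathcal Z\vee T$, the $V_x$ are independent.

Put $\zeta_x=\phi(p,V_x)$. Since $X_x=\phi(r_x,V_x)$, this field has the stated law and error probability.

**Step 2: recovering $X_S$.** Define $0=a_0<a_1<\cdots\uparrow1$ by $a_{j+1}-a_j=(1-a_{j+1})/(2L)$, and let $S_j=S(a_{j+1})\setminus S(a_j)$. Start with $Z^0=\zeta$. For $t\in[a_j,a_{j+1})$, let $\omega^n(t)$ equal $X$ on $A\cup S(a_j)$, equal $Z^n$ on $S(t)\setminus S(a_j)$, and equal $*$ elsewhere. Set
$$Z_x^{n+1}=\phi\big(q_x(\omega^n(t_x)),V_x\big),\qquad e_{j,n}=\mathbb P(o\in S_j,\ Z_o^n\ne X_o).$$

Both $\omega^n(t)$ and $\omega(t)$ are functions of $\mathcal Y$ and of the family $(t_y,X_y,U_y)_{y\in S(t)}$. On $\{t_o\ge t\}$ they therefore do not depend on $t_o$. Since $V_o$ is uniform given the earlier data, (1) yields
$$e_{j,n+1}\le\int_{a_j}^{a_{j+1}}\mathbb E\big[\Delta\big(q_o(\omega^n(t)),q_o(\omega(t))\big)\,\big|\,t_o\ge t\big]\,dt\le\int_{a_j}^{a_{j+1}}\frac{Le_{j,n}}{1-t}\,dt\le\frac{e_{j,n}}2.$$
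Thus $\mathbb P(Z^n_o\ne X_o\mid o\in S)\le2^{-n}e$, and $Z^n\to X$ on $S$ almost surely.

**Step 3: two towers.** Adjoin the following layers in order:
$$\zeta;\quad Z^1|_{S_0},Z^2|_{S_0},\dots;\quad Z^1|_{S_1},Z^2|_{S_1},\dots;\quad\dots$$
The layers on $S_0,\dots,S_{j-1}$ determine $X$ on $S(a_j)$. Hence every layer has the form $x\mapsto\phi(\theta_x,V_x)$, where $\theta$ is determined by $\mathcal Y\vee T$ and the earlier layers.

Independent variables remain independent after conditioning on one function of each. Conditional independence also passes to increasing limits of σ-algebras. So by (i) and (ii), each layer has conditionally independent coordinates given its past, whether we start from $\mathcal Y\vee T$ or from $\mathcal Z\vee T$. Both towers end at the same factor, and both bases are free because they contain $T$. Lemma 1 now gives the claimed identity.

It remains to bound $g$ and $w$. By Fano's inequality, a symbol that can be predicted with error probability $u$ has conditional entropy at most $(2+\log k)\sqrt u$. Predict $Z^n$ by $Z^{n-1}$, and sum over $j$ using concavity of the square root. This gives
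$$w\le(2+\log k)\,d\sum_{n\ge1}\sqrt{3\cdot2^{-n}e}\le5(2+\log k)\,d\sqrt e.$$
Over $\mathcal Z\vee T$, the first layer has conditional entropy at most $d\min\{H(p),(2+\log k)\sqrt e\}$. Each later layer has no more conditional entropy than in the other tower. Both bounds on $g$ follow. ∎

Taking $\mathcal Y$ trivial and $S=\Gamma$ shows that $X$ is a factor of a Bernoulli shift. The action is free by Lemma 7 below, which holds for all $\Gamma$. So [OW] proves Theorem B for amenable groups.

**From now through §6, $\Gamma$ is nonamenable.** By Bowen's theorem, $T$ may then have arbitrarily small base entropy.

**Lemma 4.** *Suppose an exploration leads from the state $(\mathcal Y,A)$ to $(\mathcal Z,A')$. For every $\varepsilon>0$ there is an isomorphism over $\mathcal Y$*
$$\mathcal Z\times B_\varepsilon\cong\mathcal Y\times B_{\varepsilon+b},\qquad 0\le b\le c\,d(A'\setminus A).$$

*Proof.* First consider one reveal of density $d\le\varepsilon/(2c)$. Use Lemma 3 with $T=B_{\varepsilon/2}$ and $p$ a point mass. Then $g\le w\le cd\le\varepsilon/2$. Multiplying both sides by $B_{\varepsilon/2-g}$ gives the claim with $b=w-g$.

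For one arbitrary reveal, adjoin a copy of $B_{\varepsilon/2}$ to the state and use it to cut the set into finitely many small pieces. Reveal the pieces in turn, obtaining factors $\mathcal Z_j$. The first case gives
$$\mathcal Z_j\times B_{\varepsilon/2}\cong(\mathcal Z_{j-1}\times B_{\varepsilon/2})\times B_{b_j}\quad\text{over }\mathcal Z_{j-1}.$$
Compose these isomorphisms from the last to the first.

For a general exploration, give each reveal its own independent catalyst, with entropies summing to $\varepsilon$. This produces a tower of Bernoulli extensions. ∎

## 4. Removing the catalyst over a free state

The next lemma says that each reveal can supply, almost exactly, the catalyst needed by an earlier reveal.

**Lemma 5.** *Let $(\mathcal Y,A)$ be a free state, and suppose that revealing $S$ gives $\mathcal Z\ne\mathcal Y$. There is $\rho\in(0,d(S)]$ with the following property. For every $\varepsilon>0$ there is a sequence of isomorphisms over $\mathcal Y$*
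$$\mathcal Z\times B_\varepsilon\cong(\mathcal Y\times B_\rho)\times B_b,\qquad b\le\varepsilon+2c\,d(S),$$
*along which each fixed event of $\mathcal Y\times B_\rho$ has distance from $\mathcal Z$ tending to zero.*

The distance between two events is the probability of their symmetric difference. The number $b$ may vary along the sequence.

*Proof.* Call a probability vector *$\delta$-uncertain* if its largest entry is at most $1-\delta$. Its entropy is then at least $\delta$.

Since $\mathcal Z\ne\mathcal Y$, there is $\delta>0$ such that the sites $x\in S$ with $2\delta$-uncertain $q_x(X_A)$ have positive density. By (L) and Markov's inequality, there is $\alpha\in(0,d(S))$ such that after any further exploration of density at most $\alpha$, a positive density of sites in $S$ remain $\delta$-uncertain. These sites are necessarily unrevealed.

Fix a finite distribution $\pi$ with $0<H(\pi)<\delta$ and a $\mathcal Y$-measurable set $D$ of density $\alpha$. Put $\rho=\alpha H(\pi)$. Using Lemma 1, identify $\mathcal Y\times B_\rho$ once and for all with $\mathcal Y\vee\xi$, where $\xi$ is i.i.d. with law $\pi$ on $D$ given $\mathcal Y$. Given $\eta>0$, it suffices to build an isomorphism under which $\xi$ differs from some $\mathcal Z$-measurable field on a set of density at most $\eta$.

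**One step.** Suppose we have reached a state $(\mathcal Y',A')$ by revealing a part of $S$ of density less than $\alpha$. Choose a $\delta$-uncertain $p$ in the support of the law of $q_o(X_{A'})$ on the event $\{o\in S\setminus A'\}$.

Ornstein's theorem gives an isomorphism $p^{\mathbb Z}\cong\pi^{\mathbb Z}\times(\pi')^{\mathbb Z}$ for some finite distribution $\pi'$. Approximate its $\pi$-coordinate, with error probability at most $\eta/2$, by a block code that reads $m$ symbols. Choose $e_0>0$ with $me_0\le\eta/2$ and $c\sqrt{e_0}\le\varepsilon/4$.

Since $\mu^{X_{A'}}$ is tail trivial, as $\Lambda\uparrow\Gamma$ we have almost surely
$$\mathbb E\Big[\big\|\operatorname{Law}(X_o\mid\mathcal Y',X_{\Gamma\setminus\Lambda})-p\big\|_1\,\Big|\,\mathcal Y'\Big]\longrightarrow\|q_o(X_{A'})-p\|_1.$$
So for some finite $\Lambda\ni o$, the left side is less than $e_0/k$ on a positive-probability part of $\{o\in S\setminus A'\}$. Among the corresponding sites, choose a $\mathcal Y'$-measurable set $S'$ of density $d'>0$ with $x\Lambda\cap S'=\{x\}$ for $x\in S'$. Take $d'$ small enough that the total density revealed stays at most $\alpha$.

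Apply Lemma 3 to $S'$ with $T=B_{\varepsilon d'/4}$. When $o\in S'$, all other sites of $S'$ lie outside $\Lambda$, so Jensen's inequality gives $e\le e_0$. Hence $g\le\varepsilon d'/4$.

Arrange $S'$ into lines, $\mathcal Y'$-measurably, and apply the Ornstein isomorphism to $\zeta$ on each line. Its $\pi$-coordinate agrees with the block code applied to $X$, except on a set of density at most $\eta d'$. Transport this coordinate, by a $\mathcal Y'$-measurable bijection, to an unused $\mathcal Y$-measurable set $D'\subset D$ of density $d'$. Call the result $\xi|_{D'}$. Applying Lemma 1 to the $\pi'$-coordinate and padding the catalyst gives
$$(\mathcal Y'\vee X_{S'})\otimes B_{\varepsilon d'/2}=(\mathcal Y'\vee\xi|_{D'})\otimes B_{b'},\qquad b'\le\varepsilon d'/2+2cd'.$$

**Exhaustion.** Repeat this step from the state $(\mathcal Y'\vee X_{S'},A'\cup S')$, using fresh catalysts and taking joins at limit ordinals. Each step has positive density, so the total reaches $\alpha$ at a countable ordinal. Then reveal the rest of $S$ using Lemma 4, with catalyst entropy $\varepsilon-\varepsilon\alpha/2$.

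The resulting tower ends at $\mathcal Z\times B_\varepsilon$. The conditional law of each new piece, given the earlier ones, depends only on $\mathcal Y$. Hence the pieces are conditionally independent given $\mathcal Y$, and they assemble into $(\mathcal Y\vee\xi)\otimes B_b$ with the required bounds. ∎

**Proposition 6.** *If $(\mathcal Y,A)$ is a free state with $\mathcal Y\subsetneq\mathcal X$, then $\mathcal X=\mathcal Y\otimes B_h$ for some $0<h<\infty$.*

*Proof.* Since $\mathcal Y$ is nonatomic, it carries a field $(\ell_x)$ with uniform marginal on $[0,1]$. Reveal the set $\{x:\ell_x<s\}$ and put
$$v(s)=\mathbb E\big[1-\max_i q_o(X_{A\cup\{\ell<s\}})(i)\big].$$
This function is continuous by (L). It vanishes exactly when the resulting factor is $\mathcal X$, so $v(0)>0=v(1)$.

Choose $0=s_0<s_1<\cdots$ converging to the first zero of $v$, with $v(s_n)$ strictly decreasing. The corresponding factors $\mathcal Y=\mathcal Z_0\subsetneq\mathcal Z_1\subsetneq\cdots$ generate $\mathcal X$.

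Let $\rho_n$ be given by Lemma 5 for the step from $\mathcal Z_n$ to $\mathcal Z_{n+1}$. Then $\sum\rho_n\le1$. Put $\Omega_n=\mathcal Z_n\times B_{\rho_n}$, and fix a dense sequence of events in each $\Omega_n$. Using Lemma 5 with $\varepsilon=\rho_{n+1}$, choose successively isomorphisms
$$\Omega_{n+1}\cong\Omega_n\times B_{b_n}\quad\text{over }\mathcal Z_n.$$
Choose the $n$-th so that the first $n$ listed events of each of $\Omega_0,\dots,\Omega_n$ lie within $2^{-n}$ of $\mathcal Z_{n+1}$.

The inverse limit of the $\Omega_n$ is $\mathcal Y\times B_h$, where $h=\rho_0+\sum b_n\in(0,\infty)$. Inside it the $\mathcal Z_n$ generate a copy of $\mathcal X$. By construction, every listed event has distance zero from this copy. So the copy is the whole inverse limit. ∎

## 5. A free state inside $X$

Proposition 6 needs a free state that uses no external randomness. No such state can be reached by exploring from the trivial state, since the only deterministic invariant sets are $\emptyset$ and $\Gamma$. We obtain one as a limit of explorations that forget their random starting points.

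**Lemma 7.** *For each $\kappa\in(0,1/2)$ there is a finite $W\subset\Gamma$, of size $O(\log(1/\kappa))$, such that the words $\lambda_x=(X_{xu})_{u\in W}$ satisfy $\mathbb P(\lambda_x=\lambda_y)\le\kappa$ whenever $x\ne y$.*

*Proof.* By faithfulness $X_o$ is not constant. By mixing, $\mathbb P(X_g\ne X_o)$ is bounded away from zero outside a finite set of $g$. For each remaining $g\ne o$, faithfulness gives $u$ with $\mathbb P(X_{gu}\ne X_u)>0$. So there are a finite $W_0$ and $\beta\in(0,1)$ such that the patterns on $xW_0$ and $yW_0$ differ with probability at least $\beta$ whenever $x\ne y$.

Fix $m$ and let $W=\bigcup_{i=1}^{3m}h_iW_0$. We claim that if the elements $h_i^{-1}h_j$, $i\ne j$, avoid a sufficiently large finite set, then
$$\mathbb P(\lambda_g=\lambda_o)\le2(1-\beta)^m\quad\text{for all }g\ne o.$$
This proves the lemma.

If the claim fails, take a sequence of counterexamples with $h_i^{-1}h_j\to\infty$. Pass to a subsequence along which each $h_i^{-1}gh_j$ is constant or tends to infinity. Link $i\ne j$ if $h_i^{-1}gh_j$ or $h_j^{-1}gh_i$ is constant. Each index is linked to at most two others, so some $m$ indices are pairwise unlinked.

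For these indices, mixing of all orders makes the events "the patterns on $h_iW_0$ and $gh_iW_0$ agree" asymptotically independent. The limit superior of the probability of their intersection is at most $(1-\beta)^m$, a contradiction. ∎

A *rule* has a finite-valued random parameter $\Theta$, fixed by $\Gamma$ and independent of everything else. For each value of $\Theta$ it specifies three equivariant finite-range maps
$$R(X,\sigma),\quad\Phi(X,\sigma),\quad\Psi(X)\ \subset\Gamma,$$
where $\sigma\subset\Gamma$ is a set of *seeds*. We require that, given $\sigma$, finitely many successive reveals uncover exactly $R$ and determine $\Phi$. Probabilities below include the average over $\Theta$.

**Lemma 8.** *Let $s\in(0,1)$, $\delta>0$, and let $\Lambda\subset\Gamma$ be finite. There are a rule and $s'\in(0,1)$ such that, for an independent i.i.d. seed set of density $s'$:*

*(a) $\mathbb P(o\in R)<\delta$;*

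*(b) $\mathbb P(o\in\Phi\triangle\Psi)<\delta$;*

*(c) on $\Lambda$, the law of $(X,\Phi)$ is within $\delta$ in total variation of the law of $X$ paired with an independent i.i.d. set of density $s$.*

*Proof.* Let $\varepsilon\to0$ through reciprocals of integers. Implied constants may depend on $s,\Lambda,\mu$. Put $n=\varepsilon^{-7}$, $M=\varepsilon^{-20}$ and $s'=\varepsilon^6$. Fix $F\subset\Gamma$ with $|F|=M$.

**An ideal model.** Open each arrow $y\to yf$, $f\in F$, with probability $(1+\varepsilon)/M$, independently of the other arrows and of $(X,\sigma)$. An *ancestor* of $x$ is a site with an open directed path to $x$, possibly of length zero. Let $O^*$ be the set of sites with at least $n$ ancestors. Let $O$ be the set of sites reachable from $\sigma$ in at most $n$ steps.

Search backwards from a site, breadth first, stopping when $n$ ancestors have been found or none remain. The search examines at most $nM$ arrows, and the ancestors it finds are within $n$ steps.

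Searches from $j$ distinct sites can be coupled with searches of independent Poisson$(1+\varepsilon)$ Galton–Watson trees, with failure probability $O(j^2n^2/M)$. Indeed, at each of the at most $jn$ processed sites, Poisson approximation costs $O(1/M)$, and an open arrow from a previously found site has probability $O(jn/M)$. For $j=O(1/\varepsilon)$ the failure probability is $O(\varepsilon^4)$.

The tree survives with probability $\theta\sim2\varepsilon$. The probability that it has exactly $i$ vertices is
$$e^{-(1+\varepsilon)i}\,\frac{((1+\varepsilon)i)^{i-1}}{i!}\le i^{-3/2}.$$
So its size lies in $[\varepsilon^{-4},\infty)$ with probability $O(\varepsilon^2)$. It follows that
$$d(O^*)=\theta+O(\varepsilon^2),\qquad d(O\triangle O^*)\le(1-s')^n+s'\varepsilon^{-4}+O(\varepsilon^2)=O(\varepsilon^2).$$

Choose $G\subset\Gamma$ greedily, of size $\lceil-\log(1-s)/\theta\rceil=O(1/\varepsilon)$, so that the sets $xG$, $x\in\Lambda$, are disjoint. Put
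$$\Phi=\{x:xG\cap O\ne\emptyset\},\qquad\Psi=\{x:xG\cap O^*\ne\emptyset\}.$$
Then $d(\Phi\triangle\Psi)=O(\varepsilon)$. The coupling for the searches from $\Lambda G$ shows that the law of $\Psi|_\Lambda$ tends to the i.i.d. law of density $s$. Thus (b) and (c) hold in the ideal model.

**Reading the arrows from $X$.** Apply Lemma 7 with $\kappa=\varepsilon^{60}$. Let $\Theta$ assign independent random subsets of $F$ to the words in $\Sigma^W$, including each element independently with probability $(1+\varepsilon)/M$. Declare $y\to yf$ open when $f\in\Theta(\lambda_y)$.

Given $X$, couple the searches in this model with the ideal searches until they examine arrows leaving two distinct sites with the same word. The ideal searches from $O(1/\varepsilon)$ sites examine $O(\varepsilon^{-28})$ arrows and are independent of $X$. So the coupling fails with probability $O(\varepsilon^{-56}\kappa)=O(\varepsilon^4)$. All estimates above used only these searches and $(X,\sigma)$, so they persist.

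Finally take $R=OW$. It is uncovered in $n+1$ reveals by following arrows forwards from the seeds, and these reveals determine $O$ and $\Phi$. Its density is at most $|W|\,d(O)=O(\varepsilon\log(1/\varepsilon))$. ∎

**Proposition 9.** *For every $a\in(0,1)$ there is a free state $(\mathcal Y,A)$, with $\mathcal Y\subset\mathcal X$ and $d(A)\le a$, that has the following property. Let $T$ be any nontrivial Bernoulli shift independent of $X$, and let $\gamma>0$. Then some state $(\mathcal Y',A')$ with $d(A'\setminus A)<\gamma$ is reached by an exploration from $(T,\emptyset)$, and also by an exploration from $(\mathcal Y\vee T,A)$.*

*Proof.* Put $s_0=1/2$. For $N\ge1$ we take rule $N$ from Lemma 8 with parameters $(s_{N-1},\delta_N,\Lambda_N)$, and call its seed density $s_N$. The parameters $\Theta_N$ are independent. Let $\sigma_N$ be independent i.i.d. sets of densities $s_N$. Define *run $N$* by
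$$\sigma_N^N=\sigma_N,\qquad\sigma_{j-1}^N=\Phi_j(X,\sigma_j^N)\quad(1\le j\le N),\qquad A^N=\bigcup_{j=1}^NR_j(X,\sigma_j^N).$$

Once rules $1,\dots,N-1$ are fixed, make the following choices, with $m_N$ and $\Lambda_N$ increasing in $N$.

- Let $m_N\ge1$ bound the total number of coordinates of $\sigma^N_{N-1}$ that can affect the values at $o$ of the sets $\sigma_j^N$ and $R_j$ with $j<N$.
- Let $\Lambda_N$ contain all coordinates on which rule $N-1$ depends at $o$. Make it so large that, for each of the first $N$ nonidentity elements $g$, an i.i.d. set of density $s_{N-1}$ has its restriction to $\Lambda_N$ consistent with $g$-invariance with probability less than $1/N$.
- Put $\delta_N=a2^{-N}/(100\,m_N|\Lambda_N|)$.

By (c) for rule $N+1$ and the independence of $\Theta_N$, the bounds (a) and (b) for rule $N$ hold in run $N+1$ with $2\delta_N$ in place of $\delta_N$. Comparison with $\Psi_N(X)$ gives
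$$d(\sigma^N_{N-1}\triangle\sigma^{N+1}_{N-1})\le3\delta_N.$$
Hence runs $N$ and $N+1$ differ at $o$, in the revealed set or in some seed set of index $j<N$, with probability at most $6m_N\delta_N$.

These probabilities are summable. So almost surely $A^N\to A$ and $\sigma_j^N\to\bar\sigma_j$ pointwise, and $d(A)\le a/10$.

Replacing $\sigma^N_{N-1}$ by $\Psi_N(X)$ and omitting $R_N$ changes these data at $o$ with probability at most $2m_N\delta_N$. Therefore $A$ and the $\bar\sigma_j$ are functions of $X$ and $(\Theta_N)$ alone.

On $\Lambda_N$, the law of $\bar\sigma_{N-1}$ is within
$$\delta_N+|\Lambda_N|\sum_{i\ge N}6m_i\delta_i\le2^{-N}$$
of the i.i.d. law of density $s_{N-1}$. So almost surely no $g\ne o$ fixes all the $\bar\sigma_j$.

By Fubini's theorem and Markov's inequality, fix values of all the $\Theta_N$ for which these almost sure statements hold and $d(A)\le a$. Let $\mathcal Y\subset\mathcal X$ be generated by $X_A$ and the $\bar\sigma_j$. This factor is free.

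By Bowen's theorem, realize the family $(\sigma_N)$ as a factor of $T$. Starting from $(T,\emptyset)$, perform runs $N,N+1,\dots$. This exploration leads to a state $(\mathcal Y'_N,A'_N)$ with
$$\mathcal Y\subset\mathcal Y'_N,\qquad A'_N=\bigcup_{i\ge N}A^i\ \downarrow\ A.$$
By (L), for every cylinder $C$,
$$\mathbb P(X\in C\mid\mathcal Y'_N)=\mu^{X_{A'_N}}(C)\longrightarrow\mu^{X_A}(C)\quad\text{in }L^1.$$
Conditioning on $\mathcal Y$ shows that $(\mathcal Y,A)$ is a state. The same runs, started from $(\mathcal Y\vee T,A)$, lead to the same state $(\mathcal Y'_N,A'_N)$. Take $N$ large. ∎

## 6. Proof of Theorem B

Apply Proposition 9 with $a$ so small that $\mathcal Y\ne\mathcal X$. This is possible by (L), because $X_o$ is not constant. Proposition 6 gives $\mathcal X\cong\mathcal Y\times B_h$ with $0<h<\infty$.

Now take $T=B_{h/3}$ and $\gamma=h/(3c)$ in Proposition 9. Apply Lemma 4 with $\varepsilon=h/3$ to both explorations that lead to $\mathcal Y'$. We obtain
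$$\mathcal Y\times B_{2h/3+b}\ \cong\ \mathcal Y'\times B_{h/3}\ \cong\ B_{2h/3+b'},$$
with $b\le h/3$ and $b'\le c$. Multiplying by $B_{h/3-b}$ gives
$$\mathcal X\cong\mathcal Y\times B_h\cong B_{h+b'-b}.\qquad∎$$

## 7. Proof of Theorem A

### 7.1 Determinantal measures and spanning forests

Let $e_1,\dots,e_m$ represent the orbits in $E$. Encode a subset of $E$ by letting $X_g\in\{0,1\}^m$ record which of $ge_1,\dots,ge_m$ it contains. We allow $\Gamma$ to act on $\ell^2(E)$ by signed permutations, which is needed when a group element reverses an edge.

Dilate $Q$ to the equivariant projection
$$P=\begin{pmatrix}Q&\sqrt{Q(1-Q)}\\ \sqrt{Q(1-Q)}&1-Q\end{pmatrix}$$
on two copies of $E$. Write $1_I$ for a coordinate projection. For disjoint $I,J\subset E$, define in the lattice of projections
$$P_{I,J}=(P\wedge1_{I^c})\vee1_J\ \le\ P^+_{I,J}=(P\vee1_J)\wedge1_{I^c}.$$
Both are decreasing in $I$ and increasing in $J$.

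For finite $I,J$, conditioning $\mathbf P^P$ on $I$ being present and $J$ absent, when this has positive probability, gives the determinantal measure of the projection $P_{I,J}-1_J+1_I$ [L, §§6–7].

For a partial configuration $\omega$, let $I$ be the set of points it declares present. Let $J$ be the set of points outside $I$ that it declares absent. Define $\mu^\omega$ by the compression of $P_{I,J}-1_J+1_I$ to $\ell^2(E)$. This map is Borel and equivariant. Each $\mu^\omega$ is tail trivial, as is the determinantal measure of every positive contraction [L].

Over any probability-preserving action, the bounded equivariant random operators form a von Neumann algebra. By mass transport it has the finite faithful trace
$$\operatorname{tr}R=\sum_e|\Gamma_e|^{-1}\,\mathbb E\langle Re,e\rangle,$$
where $e$ runs over orbit representatives in both copies of $E$. Kaplansky's formula gives, for projections $R,R'$,
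$$\operatorname{tr}(R\vee R')+\operatorname{tr}(R\wedge R')=\operatorname{tr}R+\operatorname{tr}R'.\tag{2}$$

**Verification of (C).** For invariant $(I,J)$, formula (2) shows that $P_{I,J}$ and $P^+_{I,J}$ both have trace
$$\operatorname{tr}(P\wedge1_{I^c})+\operatorname{tr}1_J-\operatorname{tr}(P\wedge1_J).$$
Hence they are equal almost surely. For finite $I_0\subset I'\subset I$ and $J_0\subset J'\subset J$ we have
$$P_{I,J_0}\le P_{I',J'}\le P^+_{I_0,J}.$$
As $I_0\uparrow I$ and $J_0\uparrow J$, the outer terms converge strongly to $P_{I,J}$ and $P^+_{I,J}$. So the middle terms converge along the net, which proves (C).

**Verification of (L).** Let $(I,J)$ and $(I',J')$ come from a jointly invariant pair $\omega,\omega'$. Both $P_{I,J}$ and $P_{I',J'}$ lie between $P_{I\cup I',J\cap J'}$ and $P_{I\cap I',J\cup J'}$. Let $D\ge0$ be the difference of these two bounds.

By (2), enlarging one argument of a meet or join raises its trace by at most the trace of the enlargement. Therefore
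$$\operatorname{tr}D\le\operatorname{tr}1_{I\triangle I'}+\operatorname{tr}1_{J\triangle J'}\le2m\,\mathbb P(\omega_o\ne\omega'_o).$$
Each of the two projections exceeds the lower bound by an operator between $0$ and $D$. Thus
$$|P_{I,J}(e,f)-P_{I',J'}(e,f)|\le D(e,e)+D(f,f).$$
Cylinder probabilities are polynomials in finitely many bounded kernel entries, so (L) follows.

**Faithfulness.** Distinct points of a determinantal measure are nonpositively correlated. So an element that acts trivially on $(2^E,\mathbf P^Q)$ must fix every point whose inclusion probability lies in $(0,1)$. For $E=\Gamma$ this proves faithfulness unless $Q$ is $0$ or $1$, in which case the system is $B_0$. Theorem B now gives part 1.

The free and wired forests are determinantal with equivariant projection kernels, and the probability of an edge is its free or wired effective resistance [BLPS]. This probability is positive, and it is less than $1$ for an edge on a cycle. A nonidentity element cannot fix two adjacent edges of a Cayley graph, so the action is faithful whenever the graph has a cycle.

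On a regular tree of degree $r\ge3$, every edge has wired probability $2/r<1$, and the same argument applies. In the remaining cases the forest is deterministic. This proves part 2.

### 7.2 Multideterminantal measures

We begin with a general observation. Suppose $\mu$ has full support, and elementary conditioning extends from finitely supported $\omega$ to a *continuous* map $\omega\mapsto\mu^\omega$. Then (C) is immediate. Each $\mu^\omega$ is tail trivial, since conditioning it on distant coordinates changes a given cylinder probability uniformly little. If $k\ge2$ the action is faithful. So only (L) needs checking.

Let $K_1,\dots,K_k$ be bounded equivariant operators on $\ell^2(\Gamma)$ with sum $1$, and put $K_*=1$. Let
$$N_\omega=\sum_{i\in[k]\cup\{*\}}K_i\,1_{\{\omega=i\}}$$
be the operator whose column $y$ is taken from $K_{\omega_y}$. Kenyon's marginal formula [Ke, §2.1] gives the cylinder of a finitely supported $\omega$ the probability $\det N_\omega$. We call the measure *uniformly nonsingular* if these determinants are positive and $\|N_\omega^{-1}\|$ is bounded over finitely supported $\omega$.

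For example, let $K_i=p_i1+C_i$, where $p$ is a positive probability vector and the $C_i$ are real equivariant operators with $\sum C_i=0$ and $\sum\|C_i\|/p_i<1$. A Neumann series bounds the inverses, and scaling the $C_i$ to zero shows that the determinants are positive. This is the invariant form of Kenyon's family $B_i+\lambda I$ [Ke, §4].

Both $N_\omega$ and $N_\omega^*$ are strongly continuous in $\omega$. Hence the inverse bound extends to all $\omega$, and $N_\omega^{-1}$ is strongly continuous. For finitely supported $\omega$ and a colouring $\eta$ of a finite set $G\subset\{\omega=*\}$, the conditional probability of $\eta$ is
$$\det(N_\omega^{-1}N_{\omega\cup\eta})=\det\big[(N_\omega^{-1}K_{\eta_y})(x,y)\big]_{x,y\in G}.$$
This formula gives the continuous extension.

To check (L), let $U=\{\omega\ne\omega'\}$. Then
$$(N_\omega^{-1}-N_{\omega'}^{-1})K_i=N_\omega^{-1}(N_{\omega'}-N_\omega)\,1_U\,N_{\omega'}^{-1}K_i.$$
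For a bounded equivariant random operator $R$, mass transport gives $\mathbb E\|1_UR\delta_y\|^2\le\|R\|^2d(U)$. By Cauchy–Schwarz, each entry of the displayed difference has expected modulus $O(d(U))$. This proves (L) and part 3.

### 7.3 Gibbs measures

Let $\mathsf C_{xy}$ be the largest change, in total variation, of the single-site conditional law at $x$ caused by changing coordinate $y$. Dobrushin's condition is $\sum_y\mathsf C_{oy}<1$. Put $\mathsf D=\sum_{n\ge0}\mathsf C^n$, which has summable rows.

Pinning the coordinates specified by $\omega$ preserves the condition and defines a unique Gibbs measure $\mu^\omega$. For a cylinder $C$ supported on $F$, Dobrushin's comparison theorem [G, Theorem 8.20] gives
$$|\mu^\omega(C)-\mu^{\omega'}(C)|\le\sum_{x\in F}\sum_y\mathsf D_{xy}\,1_{\{\omega_y\ne\omega'_y\}}.$$
This yields both continuity and (L). The observation in §7.2 and Theorem B prove part 4. ∎

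**Scope.** The isomorphisms are measurable, and I do not claim that they are finitary. For $k\ge3$, I do not know whether uniform nonsingularity can be dropped for symmetric $k$-determinantal measures.
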